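\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathbb U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Partial loop-erasures of planar random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the path that is left when a planar random walk erases only some of its loops. Suppose that each newly formed loop is erased with probability $q$ and kept otherwise. We show that for every $q>0$, the scaling limit is the same SLE$_2$ curve as for the loop-erased random walk. This settles the planar case of a prediction of Wiese and Fedorenko. The result remains true for a walk of diameter $N$ when $q$ is as small as $(\log N)^{17}/N^2$, which is optimal up to the power of the logarithm.

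We deduce this from a statement about arbitrary erasing procedures that do not look into the future: If the walk does not come back to the part of the path that it has definitively left behind, then the limit is SLE$_2$. No formula for the law of the discrete path is needed.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and background}

The main result of this paper is that the scaling limit of the planar loop-erased random walk does not depend on how thoroughly the loops are erased. Imagine a walker who tosses a biased coin whenever a loop is closed, and removes this loop only if the coin shows heads. The remaining path is not self-avoiding, and one might hope that its scaling limits interpolate between Brownian motion and SLE$_2$ when the bias varies. We will see that the limit is always SLE$_2$, even if the coin is so biased that only a power of $\log N$ erasures take place in $N^2$ steps. We begin with some background.

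\medbreak
\noindent
{\bf Background on loop-erased walks.}
The loop-erased random walk was introduced by Lawler \cite{L80}: One removes all loops of a simple random walk, in the order in which they appear. Schramm \cite{Sch} identified the candidate for its scaling limit in the plane, and convergence was proved by Lawler, Schramm and Werner. We will use their result in the following form \cite[Theorem 1.1]{LSW}. Let $D$ be a bounded Jordan domain that contains the origin, and stop a simple random walk on $N^{-1}\Z^2$ started from $0$ when it hits $\partial D$. Then its loop-erasure converges in law as $N\to\infty$. The limit is the time-reversal of a radial SLE$_2$ in $D$ that goes to $0$ from a boundary point chosen according to harmonic measure. We call this limit the \emph{reversed SLE$_2$} in $D$. Here and below, curves are compared using the uniform distance, up to increasing reparametrization.

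This theorem has been extended to multiply connected domains by Zhan \cite{Z04,Z08} and to walks on other planar graphs by Yadin and Yehudayoff \cite{YY}. In these extensions the domain or the walk changes, but every loop is still erased. The same holds for the work relating the limit to Brownian motion: SLE$_2$ can be coupled with a Brownian path of which it is a loop-erasure \cite{Z12}, and one recovers Brownian motion by attaching to it the loops of a Brownian loop-soup \cite{SS,BS}. Cao \cite{Cao} has used a partial erasure, at a given set of sites, as an intermediate step towards the full one.

Recently, Cai \cite{Cai} constructed a family of random sets that does interpolate between SLE$_2$ and the Brownian trace. He points out \cite[Section 1.2]{Cai} that the naive construction, where each newly formed loop is erased with probability $q$, is expected to give the scaling limit of the loop-erased walk for every $q>0$. This prediction goes back to the field-theoretic work of Wiese and Fedorenko \cite[Section 7]{WF}. Cai also shows that the loop-soup property that we have just mentioned characterizes chordal SLE$_2$. However, to apply such a characterization, one would first have to know that the loops removed by the coin-tossing procedure form a loop-soup.

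\medbreak
\noindent
{\bf Partial loop-erasures.}
Once some loops are kept, a site can appear several times on the path, and there are different ways to decide which loop has just been formed. We will use a definition that covers all of them. Let $Z$ be a simple random walk on $\Z^2$ started from $0$, and let $\tau$ be the first $n$ such that the segment $[Z_{n-1},Z_n]$ meets the boundary of $ND$. An \emph{erasure} of $Z$ is a sequence $(\gamma_n)_{0\le n\le\tau}$ of nearest-neighbour paths such that $\gamma_n$ goes from $0$ to $Z_n$, the path $\gamma_0$ has no step, and for each $n\ge1$ one of the following holds:
\begin{itemize}
\item The path $\gamma_n$ is obtained by adding the step $(Z_{n-1},Z_n)$ to $\gamma_{n-1}$.
\item One has $n<\tau$, and $\gamma_n$ is an initial segment of $\gamma_{n-1}$. We then say that $n$ is an \emph{erasure time}.
\end{itemize}
The erasure is \emph{non-anticipating} if it is adapted to some filtration $(\mathcal F_n)$ in which $Z$ is a simple random walk. We are interested in the case where, for some $q\in(0,1]$ and $K\ge1$,
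\begin{equation}\label{coin}
q\le P\bigl(n\hbox{ is an erasure time}\mid\mathcal F_{n-1},Z_n\bigr)\le Kq
\quad\hbox{on the event }\{n<\tau,\ Z_n\in\gamma_{n-1}\}.
\end{equation}
The basic example is to toss an independent coin with parameter $q$ at each such step and, in case of success, to cut $\gamma_{n-1}$ at its last visit to $Z_n$. One could also cut at the first visit, or at a visit selected by an opponent who knows the past.

\begin{theorem}\label{main}
Fix a bounded Jordan domain $D$ containing $0$, and $K\ge1$. For each $N$, consider a non-anticipating erasure that satisfies \eqref{coin} with $q=q_N$. As $N\to\infty$:
\begin{itemize}
\item If $q_NN^2/(\log N)^{16}\to\infty$, and in particular if $q>0$ does not depend on $N$, then the curve $\gamma_\tau/N$ converges in law to the reversed SLE$_2$ in $D$.
\item If $q_NN^2\to0$, then it converges in law to Brownian motion stopped on $\partial D$.
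\end{itemize}
\end{theorem}

The content of the theorem lies in its first item. The second one holds simply because the expected number of erasure times is at most $KqE(\tau)=O(qN^2)$, and we state it to show that the first is sharp up to logarithms. Note that when $q$ is fixed, one can take $K=1/q$, so that only the lower bound in \eqref{coin} is an assumption. We also stress that the theorem is two-dimensional. The prediction makes sense in three dimensions as well, and we do not prove it there.

\medbreak
\noindent
{\bf Erasures without returns.}
Theorem \ref{main} will follow from a statement in which no coins appear. Write $\gamma_\tau=(x_0,x_1,\ldots)$, denote by $|\gamma_n|$ the number of steps of $\gamma_n$, and put
$$k(n):=\min_{n\le m\le\tau}|\gamma_m|.$$
Then $(x_0,\ldots,x_{k(n)})$ is the part of $\gamma_n$ that will never be erased. We write $U(z,r)$ for the open disc of radius $r$ around $z$. Let $\mathcal R_N(z,r,s)$ be the event that for some $k<k'$ and $n\le\tau$,
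$$x_k\in U(Nz,rN),\qquad x_{k'}\notin U(Nz,4rN),\qquad k(n)\ge k',\qquad |Z_n-x_k|\le sN.$$
In words, the final path has passed near $Nz$ and has moved away, and the walk comes back close to that passage without destroying it.

\begin{proposition}\label{general}
Consider a sequence of non-anticipating erasures such that
\begin{equation}\label{noreturn}
\lim_{s\to0}\limsup_{N\to\infty}P(\mathcal R_N(z,r,s))=0
\quad\hbox{whenever }\overline{U(z,5r)}\subset D.
\end{equation}
Then $\gamma_\tau/N$ converges in law to the reversed SLE$_2$ in $D$.
\end{proposition}

The usual proofs of convergence rely on a discrete martingale that is given exactly by a Poisson kernel. We have no such formula here, because the chance that a piece of path survives depends on the details of the procedure. What we use instead is that a piece of path survives for sure if the walk avoids it. This gives an exact identity for every non-anticipating erasure, on an event whose probability is close to one under \eqref{noreturn}. It determines the conditional law of the exit point given the beginning of the limiting curve, and this turns out to be enough.

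Two of our ingredients are adapted from earlier work. Poisson kernel observables for Loewner chains in annuli were introduced in \cite{Z04}, following \cite{LSW}. Our proof of \eqref{noreturn} follows the scheme of Schramm's estimate on quasi-loops \cite{Sch}.

\medbreak

In Section \ref{S2}, we describe the subsequential limits and the conditional law of their exit point. In Section \ref{S3}, we show that this determines the law of the curve. We check \eqref{noreturn} under the assumptions of Theorem \ref{main} in Section \ref{S4}, and Section \ref{S5} contains some comments and questions. We use freely Donsker's theorem, the discrete Beurling estimate and the standard bounds on Green's functions in discs, for which we refer to \cite{LL}.

\section{The limiting curve and its exit point}\label{S2}

In this section and the next one, we consider non-anticipating erasures that satisfy \eqref{noreturn}.

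Let us first parametrize the final path by the time of the walk, setting $\Gamma_n:=x_{k(n)}$. The function $k(\cdot)$ is non-decreasing. If $k(n+1)>k(n)$, then the minimum that defines $k(n)$ is attained only at $n$. It follows that $|\gamma_n|=k(n)$ and $|\gamma_{n+1}|=k(n+1)=k(n)+1$, so that $\Gamma_n=Z_n$ and $\Gamma_{n+1}=Z_{n+1}$. Hence, during each step, $\Gamma$ either stays still or coincides with $Z$.

Interpolate $Z$ and $\Gamma$ linearly, stop them at $\tau$, divide space by $N$ and time by $2N^2$, and call the resulting processes $B^N$ and $\Gamma^N$. By the previous observation, $\Gamma^N[u,v]\subset B^N[u,v]$ unless $\Gamma^N$ is constant on $[u,v]$. The modulus of continuity of $\Gamma^N$ is therefore bounded by that of $B^N$, and the pair is tight.

We fix a subsequence along which $(B^N,\Gamma^N,\tau/(2N^2))$ converges in law to some $(B,\Gamma,T)$. By Skorokhod's theorem, we may assume that the convergence is almost sure. Then $B$ is a Brownian motion stopped at its exit time $T$ from $D$, and for all $u<v$,
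\begin{equation}\label{inside}
\Gamma[u,v]\subset B[u,v]\quad\hbox{unless $\Gamma$ is constant on $[u,v]$}.
\end{equation}
In particular, $\Gamma_0=0$ and $\Gamma_u\in D$ for $u<T$. We also have $\Gamma_T=B_T\in\partial D$.

\begin{lemma}\label{simple}
Almost surely, for all $u<v<T$ such that $B_v=\Gamma_u$, the curve $\Gamma$ is constant on $[u,v]$. Furthermore, $\Gamma$ is a simple curve once its intervals of constancy are removed.
\end{lemma}

\begin{proof}
Suppose that $B_v=\Gamma_u$ and that $\Gamma_w\ne\Gamma_u$ for some $w\in(u,v)$. Choose $z$ and $r$ rational such that $\Gamma_u\in U(z,r)$ and such that $\overline{U(z,5r)}$ is contained in $D\setminus\{\Gamma_w\}$. For each $s>0$, the event $\mathcal R_N(z,r,s)$ then holds for all large $N$. By \eqref{noreturn} and Fatou's lemma, this has probability zero for each given $(z,r)$, which proves the first claim.

Now suppose that $\Gamma_u=\Gamma_v$ for some $u<v<T$, and that $\Gamma$ is not constant on $[u,v]$. Let $v'>u$ be the smallest time such that $\Gamma$ is constant on $[v',v]$. Applying \eqref{inside} to small intervals ending at $v'$ gives $B_{v'}=\Gamma_{v'}=\Gamma_u$. This contradicts the first claim.
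\end{proof}

When $\eta\subset D$ is a curve started from $0$, the component of $D\setminus\eta$ that is adjacent to $\partial D$ is conformally equivalent to an annulus $\{e^{-p}<|z|<1\}$. We call $p$ the \emph{modulus} of $\eta$, with $p=\infty$ if $\eta=\{0\}$. The modulus is continuous under uniform convergence to a simple curve in $D$. It decreases strictly along a simple curve, and it tends to $0$ when the curve approaches $\partial D$.

We can therefore reparametrize $\Gamma$ as a simple curve $(\gamma(t))_{t\in[-\infty,0]}$ in such a way that its initial part $\gamma^t:=\gamma[-\infty,t]$ has modulus $-t$. Let $\mathcal G_t$ be the $\sigma$-field generated by the curve $\gamma^t$. For $t\in(-\infty,0)$, a continuous function $f$ on $\partial D$ and $y\in D\setminus\gamma^t$, define
$$h_f(y):=E_y\bigl(f(B_T)\,1_{\{B[0,T]\cap\gamma^t=\emptyset\}}\bigr),$$
where the expectation is over a new Brownian motion started from $y$. Note that $h_1>0$, because $D\setminus\gamma^t$ is connected. Put
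$$\nu_t(f):=\lim_{y\to\gamma(t)}\frac{h_f(y)}{h_1(y)}.$$
This limit exists because the tip of a simple arc is a single prime end, and because in a round annulus the ratio extends continuously to the inner circle (we will compute it in the next section). So, $\nu_t$ is the harmonic measure on $\partial D$ seen from the tip of $\gamma^t$.

\begin{lemma}\label{exit}
For almost every $t<0$, the conditional law of $\gamma(0)$ given $\mathcal G_t$ is $\nu_t$.
\end{lemma}

\begin{proof}
The curve $\Gamma$ has at most countably many intervals of constancy. By Fubini's theorem, almost every $t$ is therefore such that almost surely, there is only one time $\sigma$ with $\Gamma_\sigma=\gamma(t)$. We fix such a $t$, a continuous function $f$ (that we extend to a bounded continuous function on $\C$), a bounded continuous function $F$ on the space of curves, and $\eps>0$.

Let us start with the discrete identity. Call a lattice path $\eta$ from $0$ \emph{minimal} if $\eta/N$ lies in $D$ and has modulus at most $-t$, while no shorter initial segment of $\eta$ has this property. The final path $\gamma_\tau$ has at most one minimal initial segment, which we call $\eta^N$. Let $\sigma^N$ be the last time $n$ at which $\gamma_n=\eta^N$, and let $\rho^N$ be the first time after $\sigma^N$ at which $Z$ is at distance at least $\eps N$ from $\eta^N$. Let $\mathcal A$ be the event that these objects exist, that $\rho^N<\tau$, and that $Z$ visits no site of $\eta^N$ during $[\rho^N,\tau]$.

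The time $\rho^N$ is not a stopping time, but we can decompose according to the values of $\sigma^N$ and $\eta^N$. For given $n$ and a given minimal path $\eta$, let $\rho=\rho(n,\eta)$ be the first time after $n$ at which $Z$ is at distance at least $\eps N$ from $\eta$. The event
$$\mathcal E(n,\eta):=\{\gamma_n=\eta,\ \rho<\tau,\ \hbox{and }|\gamma_m|>|\eta|\hbox{ for all }n<m\le\rho\}$$
belongs to $\mathcal F_\rho$. Since the path can be cut at a site of $\eta$ only when the walk visits this site, we have
$$\mathcal A\cap\{\sigma^N=n,\ \eta^N=\eta\}=\mathcal E(n,\eta)\cap\{Z\hbox{ avoids $\eta$ during }[\rho,\tau]\}.$$
Define $h^N_f(\eta,y):=E_y(f(Z_\tau/N)1_{\{Z[0,\tau]\cap\eta=\emptyset\}})$. We apply the strong Markov property at $\rho(n,\eta)$, once with $f$ and once with the constant function $1$, and sum over $n$ and $\eta$. This gives
\begin{equation}\label{identity}
E\left[1_{\mathcal A}\,F(\eta^N/N)\left(f(Z_\tau/N)-\frac{h^N_f(\eta^N,Z_{\rho^N})}{h^N_1(\eta^N,Z_{\rho^N})}\right)\right]=0.
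\end{equation}

We now let $N\to\infty$ and then $\eps\to0$. For $u<\sigma$, the modulus of $\Gamma[0,u]$ is strictly larger than $-t$, and for $\sigma<u<T$ it is strictly smaller. Hence, almost surely, $\eta^N$ exists for large $N$, the curve $\eta^N/N$ converges to $\gamma^t$, and $\sigma^N/(2N^2)\to\sigma$. We have $B_\sigma=\gamma(t)$ by \eqref{inside}. Lemma \ref{simple} and the uniqueness of $\sigma$ show that
\begin{equation}\label{avoid}
B(\sigma,T]\cap\gamma^t=\emptyset.
\end{equation}
Let $\rho_\eps:=\inf\{u>\sigma:\dist(B_u,\gamma^t)>\eps\}$. By \eqref{avoid}, $\rho_\eps$ decreases to $\sigma$ as $\eps\to0$. If $\eps$ is so small that $\rho_\eps<T$, every limit point of $\rho^N/(2N^2)$ lies in $(\sigma,\rho_\eps]$. Using \eqref{avoid} again, we see that $\mathcal A$ then holds for all large $N$.

Next, if $y^N/N\to y\in D\setminus\gamma^t$, then $h^N_f(\eta^N,y^N)\to h_f(y)$. Indeed, couple the walk from $y^N$ with a Brownian motion from $y$. If the latter leaves $D$ before hitting $\gamma^t$, then the walk avoids $\eta^N$ for large $N$. Otherwise, the walk gets within distance $o(N)$ of the connected set $\eta^N$, and the Beurling estimate shows that it hits this set before $\tau$ with probability tending to one.

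It follows that every limit point of the ratio in \eqref{identity} is of the form $h_f(y)/h_1(y)$ with $y\in B(\sigma,\rho_\eps]$. As $\eps\to0$, these points $y$ converge uniformly to $\gamma(t)$. All terms in \eqref{identity} are bounded, and we conclude that
$$E\bigl[F(\gamma^t)\bigl(f(\gamma(0))-\nu_t(f)\bigr)\bigr]=0,$$
as claimed.
\end{proof}

\section{From the exit point to the driving function}\label{S3}

The property in Lemma \ref{exit} is conformally invariant, and a conformal map from $D$ onto the unit disc $\U$ extends to a homeomorphism between the closures. We can therefore suppose in this section that $D=\U$.

Let us recall how to encode a slit that grows from the origin. For $p>0$ and $x\in\R$, define
$$V_p(x):=2\sum_{n\ge1}\frac{\sin(nx)}{\sinh(np)}.$$
We use Komatu's version of Loewner's equation for doubly connected domains, in the form given in \cite[Sections 2 and 4]{Z04}, with the two boundary circles exchanged and restricted to the circle that does not carry the slit. It reads as follows. Let $\gamma$ be a simple curve started from $0$ and parametrized as above. Then there exist conformal maps $g_t$ from $\U\setminus\gamma^t$ onto $\{e^t<|z|<1\}$ that preserve the unit circle, and a continuous real function $W$ on $(-\infty,0)$, such that $g_t(y)\to e^{t+iW_t}$ as $y\to\gamma(t)$ and
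\begin{equation}\label{loewner}
\partial_t\varphi_t(\theta)=V_{-t}(\varphi_t(\theta)-W_t),\qquad\hbox{where }g_t(e^{i\theta})=e^{i\varphi_t(\theta)}.
\end{equation}
This family is unique up to a rotation that does not depend on $t$. (The normalization can be checked by noting that $V_p$ extends holomorphically to the strip $\{0<\Im x<p\}$, and that its imaginary part on the upper side is $-1$ away from the poles.)

Since $V_p$ and $V_p'$ are $O(e^{-p})$ as $p\to\infty$, the function $\varphi_t$ converges as $t\to-\infty$. The limit is a translation: After Schwarz reflection, the maps $g_t$ are defined on domains that exhaust $\C\setminus\{0\}$, so that they converge to a rotation. We fix the normalization by requiring that $\varphi_t(\theta)\to\theta$. With this choice, $g_t$ and $e^{iW_t}$ are functions of $\gamma^t$. Conversely, $e^{iW}$ determines $\varphi$ via \eqref{loewner}. It therefore determines the boundary values of $g_t^{-1}$ on the unit circle, hence $g_t^{-1}$ itself, and finally $\gamma$.

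We will also need the identity
\begin{equation}\label{burgers}
\partial_pV_p=V_p''+V_pV_p'.
\end{equation}
To see why it holds, put $\vartheta_p(x):=\sum_{n\in\Z}(-1)^ne^{-n^2p+inx}$. Jacobi's triple product formula shows that $V_p=2\vartheta_p'/\vartheta_p$, and \eqref{burgers} follows from the heat equation $\partial_p\vartheta_p=\vartheta_p''$.

\begin{lemma}\label{driving}
If a random simple curve $\gamma$ from $0$ to $\partial\U$ satisfies the conclusion of Lemma \ref{exit}, then $e^{iW}$ is a stationary Brownian motion on the unit circle, with variance $2$ per unit time. In particular, the law of $\gamma$ is uniquely determined.
\end{lemma}

\begin{proof}
Let us first compute $\nu_t$, writing $p=-t$. In the annulus $\{e^{-p}<|z|<1\}$, consider the harmonic function that vanishes on the inner circle and is equal to $e^{inx}$ at the point $e^{ix}$ of the outer circle. Its value at $e^{ix-y}$ is $e^{inx}\sinh(n(p-y))/\sinh(np)$ for $n\ne0$, and $(p-y)/p$ for $n=0$. As $y\to p$, the ratio of the former to the latter converges to $e^{inx}np/\sinh(np)$.

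Write $\gamma(0)=e^{i\Theta}$ and $X_t:=\varphi_t(\Theta)-W_t$. By the previous computation, the assumption means that for almost every $t$, the variable $X_t$ (modulo $2\pi$) is independent of $\mathcal G_t$ and has density
$$\frac1{2\pi}\Bigl(1+2\sum_{n\ge1}\frac{np\cos(nx)}{\sinh(np)}\Bigr)=\frac{1+pV_p'(x)}{2\pi}.$$
Let $\mathcal T$ denote the set of these good times, and fix $n\ne0$. For $t\in\mathcal T$, we have
$$E(e^{inX_t})=a(t):=\frac{np}{\sinh(np)}.$$
Furthermore, $(2\pi)^{-1}\int_0^{2\pi}e^{inx}V_p(x)dx=i/\sinh(np)$. Using \eqref{burgers} to replace $V_pV_p'$, we get
\begin{align*}
E\bigl(in\,e^{inX_t}V_p(X_t)\bigr)
&=\frac{in}{2\pi}\int_0^{2\pi}e^{inx}\bigl(V_p+p\,\partial_pV_p-pV_p''\bigr)(x)\,dx\\
&=-\partial_p\Bigl(\frac{np}{\sinh(np)}\Bigr)-\frac{n^3p}{\sinh(np)}
=a'(t)-n^2a(t).
\end{align*}

Now take $t_0<t$ in $\mathcal T$ and a bounded $\mathcal G_{t_0}$-measurable variable $Y$. The function $\psi(u):=E(Ye^{inW_u})$ is continuous. By \eqref{loewner},
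$$e^{inW_t}e^{inX_t}-e^{inW_{t_0}}e^{inX_{t_0}}=\int_{t_0}^te^{inW_u}\,in\,e^{inX_u}V_{-u}(X_u)\,du.$$
We multiply by $Y$ and take expectations. Since $X_u$ is independent of $\mathcal G_u$ for almost every $u$,
$$a(t)\psi(t)-a(t_0)\psi(t_0)=\int_{t_0}^t\bigl(a'(u)-n^2a(u)\bigr)\psi(u)\,du.$$
By continuity, this holds for all $t\in(t_0,0)$. As $a>0$, it follows that $\psi'=-n^2\psi$. In other words,
$$E\bigl(e^{inW_t}\mid\mathcal G_{t_0}\bigr)=e^{inW_{t_0}}e^{-n^2(t-t_0)}.$$
These are the transition probabilities of the Brownian motion in the statement. Letting $t_0\to-\infty$ shows that $e^{iW_t}$ is uniformly distributed. Since $\mathcal T$ is dense and $W$ is continuous, this identifies the law of $e^{iW}$, and hence that of $\gamma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{general}]
By tightness and Lemmas \ref{simple}, \ref{exit} and \ref{driving}, the curve $\gamma_\tau/N$ converges in law, and its limit is the same for all non-anticipating erasures that satisfy \eqref{noreturn}. The usual loop-erasure is one of them. This is the case $q=K=1$ of the next section, which does not use the present one. By the theorem of \cite{LSW} recalled in the introduction, the common limit is the reversed SLE$_2$.
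\end{proof}

\section{Conclusion of the proof of Theorem \ref{main}}\label{S4}

We now assume \eqref{coin}, and we have to prove \eqref{noreturn}. Put
$$L:=\log N\qquad\hbox{and}\qquad\xi:=q^{-1/2}.$$
Our assumption on $q$ says that $N/(\xi L^8)\to\infty$. The letters $c$ and $C$ stand for positive constants that depend only on $D$ and $K$.

A walk that comes close to an old part of the path must be shown to visit many more than $1/q$ of its sites. When $q$ is small, connectedness of the path is not enough for this. We will use the fact that rare erasures leave the path almost two-dimensional up to the scale $\xi$.

\begin{lemma}\label{mass}
There exists $c_0>0$ such that, with $m:=\lceil c_0\xi^2/L^7\rceil$ and with probability tending to one, all the paths $\gamma_n$ for $n<\tau$ have the following property:
\begin{equation}\label{thick}
\hbox{Every subpath of diameter at least $\xi$ visits at least $m$ distinct sites.}
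\end{equation}
\end{lemma}

\begin{proof}
We may assume that $\xi\ge2$, since otherwise $m=1$. We claim that the following three facts hold with probability tending to one, for a suitable constant $C$:
\begin{enumerate}
\item No site is visited more than $CL^2$ times before $\tau$.
\item For each site $x$, at most $CL^2$ erasure times $n$ satisfy $|Z_n-x|\le\xi$.
\item For each $j\ge1$, every portion of $j$ consecutive steps of $Z$ before $\tau$ has diameter at most $C\sqrt{jL}$.
\end{enumerate}
The Green's function of the walk killed at $\tau$ is bounded by $CL$. Hence, from any starting point, the expected time spent in a set $A$ is at most $CL|A|$. By the Markov property, this time exceeds $2jCL|A|$ with probability at most $2^{-j}$. We take $j=\lceil5L\rceil$ and use a union bound over $O(N^2)$ sets. This proves (1), and it shows that the time spent within distance $\xi$ of any site is at most $C\xi^2L^2$. Each of these steps is an erasure time with conditional probability at most $K/\xi^2$, so that (2) follows from a binomial tail bound. Finally, $\tau\le N^2L$ with probability tending to one, and (3) follows from Azuma's inequality and a union bound.

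Consider now a subpath of $\gamma_n$ of diameter at least $\xi$, and let $x$ be its first site. Stop it when it first gets to distance at least $\xi/2$ from $x$. The stopped path $\beta$ stays within distance $\xi$ of $x$.

Each step of $\beta$ was added by some step of $Z$. Suppose that two consecutive steps of $\beta$ were added at times $j$ and $j'>j+1$. Then $j'-1$ is an erasure time, at which the walk was at their common site. Different such pairs give different erasure times. By (2), $\beta$ is therefore a concatenation of at most $CL^2+1$ unbroken portions of $Z$, and one of them has diameter at least $c\xi/L^2$. By (3), this portion has at least $c\xi^2/L^5$ steps, and by (1) it visits at least $c\xi^2/L^7$ distinct sites.
\end{proof}

\begin{lemma}\label{hits}
Fix $0<s<r$. The following holds for all large $N$. Let $y\in\Z^2$, and let $\beta$ be a nearest-neighbour path that satisfies \eqref{thick}, has diameter at least $rN-1$ and passes within distance $sN$ of $y$. Then, with probability at least $1-C(s/r)^c$, a simple random walk started from $y$ visits at least
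$$M:=\lfloor c\,sN\xi/L^8\rfloor$$
distinct sites of $\beta$ before it leaves $U(y,rN)$.
\end{lemma}

\begin{proof}
Take $R\in[2sN,rN/10]$ and put $J:=\lfloor R/(3\xi)\rfloor$. Note that $J\ge L$ for large $N$. The path $\beta$ crosses each of the $J$ bands
$$\{x:R+3j\xi\le|x-y|<R+3(j+1)\xi\},\qquad0\le j<J.$$
Each band therefore contains a subpath of diameter at least $3\xi-2\ge\xi$. By \eqref{thick}, we can choose $m$ sites of $\beta$ in each band. Let $A$ be the set of these $mJ$ sites.

Start a walk from a site $w$ with $|w-y|\le R/2$, kill it when it leaves $U(y,4R)$, and let $G$ be its Green's function. For $x,x'\in A$, we have
$$c\le G(w,x)\le C,\qquad cL\le G(x,x)\le CL,\qquad G(x,x')\le C\log\frac{8R}{1+|x-x'|}.$$
Summing band by band, we see that for each $x\in A$,
$$\sum_{x'\in A}G(x,x')\le CmL+Cm\sum_{j=1}^J\log\frac{CJ}{j}\le CmJ.$$
Let $H$ be the number of distinct sites of $A$ that the walk visits. The probability to reach $x'$ from $x$ is $G(x,x')/G(x',x')$. Hence $E(H)\ge cmJ/L$, and by the Markov property,
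$$E(H^2)\le2\sum_{x,x'\in A}\frac{G(w,x)}{G(x,x)}\,\frac{G(x,x')}{G(x',x')}\le C\Bigl(\frac{mJ}{L}\Bigr)^2.$$
The Paley--Zygmund inequality shows that $H\ge cmJ/L$ with probability at least $c$. This lower bound is at least $M$ if the constant in the definition of $M$ is small enough.

We apply this successively with $R_j:=2\cdot10^jsN$, for all $j\ge0$ such that $R_j\le rN/10$. The attempt at scale $R_j$ starts where the previous one ended, which is within distance $R_j/2$ of $y$. There are at least $\log_{10}(r/(20s))$ attempts, and each of them succeeds with conditional probability at least $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{general}, it remains to check \eqref{noreturn}. Fix $z$ and $r$ with $\overline{U(z,5r)}\subset D$, let $s<r$, and write $U_j:=U(Nz,jrN)$. Let $a_1$ be the first time at which $Z$ is in $U_2$. Inductively, let $b_i$ be the first time after $a_i$ at which $Z$ is outside $U_4$, and let $a_{i+1}$ be the first time after $b_i$ at which it is in $U_2$. After each $b_i$, the walk has a probability bounded from below (in terms of $D$ and $r$) to reach $\partial(ND)$ before $U_2$. The number $I$ of indices $i$ with $a_i<\tau$ is therefore tight as $N\to\infty$.

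Fix $i\ge1$, write $a=a_{i+1}$, and suppose that $a<\tau$. Let $\Xi$ be the union of those maximal subpaths of $\gamma_{a-1}$ in $U_2$ that meet $U_1$. The path $\gamma_{a-1}$ ends outside $U_2$, so that each of these subpaths has diameter at least $rN-1$. Let $n_1<n_2<\cdots$ be the times in $[a,\tau)$ at which $Z$ visits a site of $\Xi$ for the first time since $a$. Define $\mathcal H_i$ to be the event that $a<\tau$ and that:
\begin{itemize}
\item The path $\gamma_{a-1}$ satisfies \eqref{thick}.
\item The walk gets within distance $sN$ of $\Xi$ during $[a,\tau)$.
\item For each $j$ such that $n_j$ exists, $Z_{n_j}\in\gamma_{n_j-1}$ and $n_j$ is not an erasure time.
\end{itemize}
We apply Lemma \ref{hits} at the first time after $a$ when the walk is within distance $sN$ of $\Xi$. The disc of radius $rN$ around its position is then contained in $U_4$. So, the probability that the first two conditions hold and that $n_M$ does not exist is at most $C(s/r)^c$. On the other hand, by \eqref{coin} and successive conditioning, the probability that $n_M$ exists and that the third condition holds is at most $(1-q)^M$. Since $qM\ge csN/(\xi L^8)-1\to\infty$, we obtain
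\begin{equation}\label{Hi}
\limsup_{N\to\infty}P(\mathcal H_i)\le C(s/r)^c.
\end{equation}

Suppose now that the conclusion of Lemma \ref{mass} holds, and that $\mathcal R_N(z,r,s)$ occurs with indices $k<k'$ and time $n$. Let us show that $\mathcal H_i$ holds for some $i<I$. Let $n'\le n$ be the first time at which $k(\cdot)=k'$. Then $\gamma_{n'}=(x_0,\ldots,x_{k'})$, and this path is an initial segment of all later ones. The walk has visited $x_k\in U_1$ before $n'$, it is outside $U_4$ at time $n'$, and it is in $U_2$ at time $n$. Hence, for some $i\ge1$,
$$b_i\le n'<a:=a_{i+1}\le n<\tau.$$
For this $i$, we have $x_k\in\Xi$, so that the first two conditions in $\mathcal H_i$ hold.

For the third one, note that for $n''\ge n'$, all sites of $\gamma_{n''}$ with index at least $k'$ belong to $Z[n',n'']$. The walk does not visit $U_2$ during $[n',a-1]$. It follows that $\Xi\subset\{x_0,\ldots,x_{k'-1}\}$, and in particular that $Z_{n_j}\in\gamma_{n_j-1}$. It also follows that $Z_{n_j}\notin Z[n',n_j-1]$, so that \emph{every} occurrence of $Z_{n_j}$ in $\gamma_{n_j-1}$ has an index smaller than $k'$. An erasure at time $n_j$, whichever occurrence it selects, would then give $|\gamma_{n_j}|<k'$. This is impossible because $k(n')=k'$. So $\mathcal H_i$ holds.

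Combining this with Lemma \ref{mass} and \eqref{Hi}, we get that for each $i_0$,
$$\limsup_{N\to\infty}P(\mathcal R_N(z,r,s))\le\limsup_{N\to\infty}P(I>i_0)+Ci_0(s/r)^c.$$
Letting $s\to0$ and then $i_0\to\infty$ proves \eqref{noreturn}, and the theorem.
\end{proof}

\section{Remarks}\label{S5}

\subsection{Where the value $\kappa=2$ comes from}
The erasing procedure plays no role in Section \ref{S3}. The speed of the driving function comes out of \eqref{burgers}, that is, out of the relation between the Poisson kernel of an annulus and the vector field in Loewner's equation. The convergence theorem of \cite{LSW} was used only to recognize the limit as the time-reversal of radial SLE$_2$. That the limit exists, is conformally invariant and does not depend on the procedure follows from Lemmas \ref{simple}, \ref{exit} and \ref{driving} alone.

\subsection{How few erasures are needed}
When $q=(\log N)^{17}/N^2$, the expected number of erasure times is $O((\log N)^{17})$. The final path is then a concatenation of that many portions of the original walk, and it nevertheless converges to a simple curve. There is no contradiction with Lemma \ref{mass}: The path is almost two-dimensional up to the scale $\xi=N/(\log N)^{17/2}$, but this scale disappears in the limit.

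\subsection{Some questions}
We have not treated the following points.
\begin{itemize}
\item Does the partially erased walk in three dimensions converge to the limit constructed by Kozma \cite{Koz}? The identity \eqref{identity} is valid in any dimension, but our proof also uses the Beurling estimate and Loewner's equation.
\item The exponent $16$ in Theorem \ref{main} is what our estimates give, and we have no reason to think that it is optimal. For a given procedure, what is the exact order of $q$ at which the transition takes place, and what is the scaling limit there?
\item By Lemma \ref{simple}, condition \eqref{noreturn} forces the limit to be simple. Is the converse true for non-anticipating erasures? If so, the reversed SLE$_2$ would be the only simple curve that can be obtained from planar random walk by erasing loops without knowing the future.
\end{itemize}

\end{document}
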